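\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\ord}{ord}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{pp}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}

\title{The Fermat-type equation $x^r+y^r=2z^p$ for every prime $r\geq5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every prime $r\geq5$ and every sufficiently large prime $p$ the equation $x^r+y^r=2z^p$ has no primitive solution with $|z|>1$. No space of newforms is computed. Congruences modulo 16 between the point counts of four Frey curves show that only a newform with complex multiplication can obstruct the modular method. We then eliminate it by a formal immersion argument over $\Q(\zeta_r)$, which covers both split and non-split Cartan images.
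\end{abstract}

\section{Introduction}

Fix a prime $r\geq5$ and a positive integer $d$. An integer solution of
\begin{equation}\label{main}
x^r+y^r=dz^p
\end{equation}
is \emph{primitive} if $\gcd(x,y)=1$, and \emph{trivial} if $|z|\leq1$. One expects all primitive solutions to be trivial once the prime $p$ is large. For $r=5$ this was proved for many $d$ by Billerey and by Billerey--Dieulefait (see \cite{BD}). Dieulefait and Freitas \cite{DF} used $\Q$-curves to treat $r=5$ and $d=2,3$ for a positive density of exponents, and the case $d=3$ was completed in \cite{BCDF}. Freitas \cite{Fr15} constructed Frey curves for all $r$.

There are two obstacles to a general result. The first is that the relevant Hilbert newforms cannot be computed when $r$ varies. Freitas \cite{Fr26} recently overcame this for each $r\geq11$ and certain $d>2$ divisible by all the primes in a finite set, which is defined in terms of those newforms. His introduction surveys the earlier results, which either restrict $r$, $p$ or the solution, or assume a form of the Frey--Mazur conjecture; see also \cite{Leg}. The second obstacle is that for $d=1,2$ the solutions $(1,0,1)$ and $(1,1,1)$ produce newforms that no comparison of traces can eliminate. The case $d=1$ is part of Beal's conjecture, a Lean proof of which was released by OpenAI in December 2026 (see \cite[\S1.3]{Chi}). That statement allows no coefficients. Here we overcome both obstacles for $d=2$.

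\begin{tm}\label{tm1}
Let $r\geq5$ be a prime. For every prime $p$ that is sufficiently large in terms of $r$, the equation $x^r+y^r=2z^p$ has no non-trivial primitive solutions.
\end{tm}

Each remaining $p$ contributes finitely many primitive solutions \cite{DG}, so we obtain the following.

\begin{cor}
Let $m$ be a positive integer with a prime factor $\geq5$. The equation $x^m+y^m=2z^n$ has only finitely many solutions $(x,y,z,n)$ with $\gcd(x,y)=1$, $|z|>1$ and $n\geq2$.
\end{cor}

Part of the proof also gives, for half of the primes $r$, a result like that of \cite{Fr26} with explicit coefficients.

\begin{tm}\label{tm2}
Let $r\geq5$ be a prime with $r\equiv2\pmod3$. Let $d$ be divisible by $32$, but not by $3$ or by any prime $\equiv1\pmod r$. For $p$ sufficiently large in terms of $r$ and $d$, equation (\ref{main}) has no non-trivial primitive solutions.
\end{tm}

We have not made the bounds on $p$ explicit.

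Our Frey curves are variants of those in \cite{DF,Fr15}. Primes inert in $\Q(\zeta_r)/\Q(\zeta_r)^+$, and $2$-power congruences for traces at the primes above $3$, are already used in \cite{Fr26}. The last step follows the method of Mazur \cite{Maz}, as extended to several cusps by Kamienny and Merel (see \cite{Mer}) and to Cartan images by Darmon--Merel \cite{DM} and Ellenberg \cite{Ell}. The lack of a real quadratic version of Ellenberg's theorem is what restricts the exponents in \cite{DF}. We avoid the need for one by working over $\Q(\zeta_r)$ and using a different rank zero quotient for each character modulo $r$. Serre's uniformity over number fields, which would also give this last step, has recently been deduced from the Bombieri--Lang conjecture \cite{BL}, of which a proof has been announced. We use none of these statements, nor Beal's conjecture.

\section{Factoring the equation}

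From now on $d$ is either $2$ or as in Theorem \ref{tm2}. Let $\zeta$ be a primitive $r$-th root of unity, $K=\Q(\zeta)$, $K^+$ its real subfield and $\rr$ the prime of $K^+$ above $r$. Given a non-trivial primitive solution, $x$ and $y$ are odd, so $u=(x+y)/2$ and $v=(x-y)/2$ are non-zero coprime integers of opposite parity. Put
$$\omega=\zeta+\zeta^{-1},\qquad \theta=\frac{1+\zeta}{1-\zeta},\qquad
B=v+\theta u=\frac{x+\zeta y}{1-\zeta},\qquad \phi=B\bar B=v^2-\theta^2u^2 .$$
A subscript $j$ on $\theta$ and $\phi$, and later on $\epsilon$ and $\beta$, denotes the image under $\zeta\mapsto\zeta^j$. Let
$$\epsilon=\frac{\theta_2^2-\theta_1^2}{4}=\frac{1+\omega}{4-\omega^2},\qquad\text{so that}\qquad
\phi_1-\phi_2=4\epsilon u^2,\quad \theta_2^2\phi_1-\theta_1^2\phi_2=4\epsilon v^2 .$$
We have $K=K^+(\theta)$ and $\theta\equiv1\pmod 2$, and $\omega+2$ is a square in $K^+$. The elements $\theta^2=(\omega+2)/(\omega-2)$ and $\epsilon$ are units outside $\rr$ and have valuation $-1$ at $\rr$. The first is totally negative, while the second takes both signs at the real places.

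We have $x^r+y^r=2u\Phi$, where
\begin{equation}\label{Phi}
\Phi=\prod_{j=1}^{r-1}(x+\zeta^jy)=u^{r-1}+\binom r2u^{r-3}v^2+\dots+rv^{r-1}.
\end{equation}
It is classical that the $x+\zeta^jy$ with $0\leq j<r$ are pairwise coprime outside $r$, that every prime $\neq r$ dividing $\Phi$ is $\equiv1\pmod r$, and that $\ord_r\Phi$ is $1$ if $r\mid u$ and $0$ otherwise. Hence $u,\phi_1,\phi_2$ are pairwise coprime outside $\rr$, and their valuations outside $2rd$ are divisible by $p$. For $p\geq5$, either $u$ is odd and $d=2$, or $16\mid u$. If $u$ is even, we exchange $x$ and $y$ if necessary so that $v\equiv-1\pmod4$.

The next lemma lets us avoid hypotheses on class numbers. Let $K_0$ be the largest subfield of $K$ of $2$-power degree, and $K_0^+$ its real subfield.

\begin{lemma}\label{norm}
The class number of $K_0$ is odd. Let $\alpha\in K^{+*}$ have even valuation at every prime $\neq\rr$, and suppose that two of the following hold: $\alpha$ is totally positive; $\ord_\rr\alpha$ is even; $K^+(\sqrt\alpha)$ is unramified at $2$. Then $\ord_\rr\alpha$ is even, and $\alpha$ is a local square at some prime above $3$.
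\end{lemma}

\begin{proof}
The maximal pro-$2$ extension of $\Q$ unramified outside $r\infty$ has a Galois group with cyclic abelianization. It is therefore cyclic, and equals $K_0$. So the only quadratic extension of $K_0^+$ unramified outside $r\infty$ is $K_0$, which ramifies at $r$ and at $\infty$. Moreover, the class number of $K_0$ and the narrow class number of $K_0^+$ are odd. In each of the three cases it follows that the norm of $\alpha$ to $K_0^+$ is a square. Both conclusions follow, since $K^+/K_0^+$ is Galois of odd degree and totally ramified at $r$.
\end{proof}

\section{The Frey curves}

We write
$$C(a,b):Y^2=X(X^2+2aX+b),\qquad D(A_1,A_2):Y^2=X(X+A_1)(X+A_2).$$
For the first curve we always put $c=a^2-b$. It has $\Delta=64b^2c$ and $j=64(b+4c)^3/(b^2c)$, and its twist by $s$ is $C(sa,s^2b)$. It is $2$-isogenous to $C(-2a,4c)$, for which the pair $(b,c)$ becomes $(4c,4b)$. For the second curve, note that $D(A_1,A_2)\simeq D(-A_1,A_2-A_1)$. To a solution we attach four curves over $K^+$:
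\begin{align*}
E&=C(v,\phi_1), & c&=\theta^2u^2,\\
G^+&=C(2u,\phi_1/\epsilon), & c&=-\phi_2/\epsilon,\\
G^-&=C(2v,\theta_2^2\phi_1/\epsilon), & c&=-\theta_1^2\phi_2/\epsilon,\\
H&=D(\phi_1,\phi_2).
\end{align*}
Over $K$ we have $E=D(B,\bar B)$. The solution $(1,1,1)$ has $v=0$ and gives $j(E)=1728$. To eliminate the corresponding newform we will use the following theorem, which is proved in Section \ref{cartan}.

\begin{tm}\label{cusp}
Let $p$ be sufficiently large in terms of $r$. Suppose that $u=U^p$ with $U$ prime to $2r$, and that the Galois image on $E[p]$ lies in the normalizer of a Cartan subgroup. Then $U$ divides $(r-1)p^3(p^2-1)$.
\end{tm}

\subsection{Reduction of the Frey curves}\label{red}

The four curves are semistable outside $2r$, and $p$ divides the valuations of their discriminants outside $2rd$. The curves $G^\pm$ have good reduction at the primes dividing $d$ but not $2r$, and potentially good reduction at $\rr$. If $r\mid u$, then at $\rr$ the curve $G^-$ has good reduction and $E$ has multiplicative reduction. If $r\nmid u$, then $E$ has potentially good reduction at $\rr$, with inertia of order $4$.

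Fix a prime of $\bar\Q$ above $2$. Let $L$ be the completion of the maximal unramified extension of $\Q_2$, with ring of integers $W$ and $\ord 2=1$. Every unit of $W$ is a square modulo $2$, and a unit $\equiv1\pmod2$ is a square if and only if it is $\equiv1\pmod 4$.

\begin{pp}\label{cond}
Over $L$ the following hold.
\begin{enumerate}
\item For non-zero $s\in W$, the curve $D(1,4s)$ has conductor exponent at most $3$, and its twist by $-1$ has exponent $4$.
\item If $u$ is odd, then $H$ has exponent $3$. The curve $E$ has exponent $5$, and inertia acts on its $3$-adic Tate module through a finite $2$-group.
\item If $u$ is even, then $E$ and the twist of $H$ by $-1$ have multiplicative reduction.
\end{enumerate}
\end{pp}

\begin{proof}
Apply Tate's algorithm to the model $Y^2+2XY=X^3+4sX^2+4sX$ of $D(1,4s)$. For $\ord s=0,1$ it gives types $I_1^*$, $III^*$ and exponent $3$. The reduction is good for $\ord s=2$ and multiplicative for $\ord s\geq3$. As $L(\sqrt{-1})$ has conductor exponent $2$, this proves (1).

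If $u$ is odd, then $\phi_1\equiv-1\pmod4$ and $H\simeq D(-\phi_1,-4\epsilon u^2)$. If $u$ is even, then $\phi_1\equiv-B\equiv1\pmod 4$, the twist of $H$ is $D(\phi_1,4\epsilon u^2)$, and $E\simeq D(-B,-2\theta u)$. All three curves have the shape in (1). Finally, for $u$ odd $E$ has integral $j$-invariant, type $III$ and $\ord\Delta=6$. In particular $\Delta$ is a cube in $L$, so inertia acts through a subgroup of $Q_8$.
\end{proof}

\begin{pp}\label{two}
Let $r\geq7$ and let $G=C(a,b)$ be one of $G^\pm$. Then $\pm\epsilon$ are non-squares in $L$, the conductor exponent of $G$ is at most $6$, and $M=L(G[3])$ has Galois group $Q_8$ over $L$.

Let $G'=C(a',b')$ be a curve over $L$ with $L(G'[3])=M$, $b'/b\in\pm L^{*2}$ and $c'=-b'w^2$, where $w\in L$ and $w\neq-1$. Then $w$ is a unit and $\ord(1+w)$ is odd. If $b'/b$ is a square, then $4\mid\ord b'$.
\end{pp}

\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius of $W$. The rule $\alpha^2/\mathrm{Fr}(\alpha)\equiv1+2\delta(\alpha)\pmod4$ defines a homomorphism $\delta:W^*\to\bar\F_2$. It sends $-1$ and $\sqrt{-3}$ into $\F_4$. On the other hand $\delta(1+\omega)=1/(\omega-1)\notin\F_4$, because $\zeta^4\neq\zeta^{\pm1}$. Modulo squares, $\epsilon$ and $b$ are $\pm(1+\omega)$, so neither lies in $\langle-1,\sqrt{-3}\rangle L^{*2}$. Also $\ord\Delta(G)=6$, which bounds the conductor.

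Consider any curve $C(a_0,b)$ whose invariant $c$ is $-bw^2$ with $w\in W^*$. By the solution of the quartic, the field $M_0$ of its $3$-torsion abscissae is generated by any two of the three numbers $(c_4-12\Delta^{1/3})^{1/2}$. After division by $16$ the radicands are $b+4c+3bg^2$ with $g^3=w$, and these are $\equiv b(1-g^2)\pmod4$. If $w\equiv1\pmod 2$, we obtain
$$M_0=L\Big(\sqrt{-1},\sqrt{b\sqrt{-3}}\Big),$$
of degree $4$. This applies to $G$, since $a$ is even, and shows that $\mathrm{Gal}(M/L)=Q_8$. If $w\not\equiv1\pmod2$, the products of two radicands have the classes of
$$\frac{1+g+g^2}{1-g+g^2}=1+\frac{2g}{1-g+g^2}\not\equiv-1\pmod4,$$
and therefore $\sqrt{-1}\notin M_0$.

Now consider $G'$. Passing to the isogenous curve replaces $w$ by $1/w$, so we may suppose that $b'=s^2b$. Then $G'$ is the twist by $s$ of a curve $C(a_0,b)$ with $a_0^2=b(1-w^2)$. As $\pm b$ are non-squares, $w$ is a unit. By the previous paragraph $w\equiv1\pmod2$, so $a_0$ is even. One of $1\pm w$ has valuation $1$ and their product is $a_0^2/b$, so $\ord(1+w)$ is odd.

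It remains to show that $\ord s$ is even. Let $f,f_0$ be the cubics defining $G$ and $C(a_0,b)$. The $3$-division polynomial of $G$ is $3X^4+8aX^3+6bX^2-b^2$, with derivative $12f$. By the radical formulas, all differences of its roots have valuation $1$. Thus a root $X_1$ satisfies $\ord f(X_1)=1$ and $\ord f'(X_1)\geq1$. The division polynomials of the two curves agree modulo $16$, so the second has a root $X_0\equiv X_1\pmod2$. Since $f\equiv f_0\pmod4$, we get $f_0(X_0)/f(X_1)=1+2\alpha$ with $\alpha$ integral in $M_0$. Now $M$ is obtained from $M_0$ by adjoining either $\sqrt{f(X_1)}$ or $\sqrt{sf_0(X_0)}$. Hence $M_0(\sqrt s)=M_0(\sqrt{1+2\alpha})$.

If $\varpi$ is a uniformizer of $M_0$, then $(\sqrt{1+2\alpha}-1)/\varpi^2$ is integral, so the discriminant of this extension of $M_0$ divides $\varpi^4$. If $\ord s$ were odd, $M_0(\sqrt s)/L$ would have three quadratic subfields of discriminant $2^2$ and four of discriminant $2^3$. Its discriminant over $M_0$ would then be $\varpi^{18-12}=\varpi^6$, a contradiction.
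\end{proof}

\subsection{Counting points modulo 16}

Let $\F$ be a finite field of odd order $N$. For $\alpha\in\F^*$ let $[\alpha]\in\F_2$ be its class modulo squares, and put $\si=[-1]$. Congruences between quotients of point counts and square classes are modulo $2$, and include the assertion that the quotient is an integer.

\begin{lemma}\label{count}
For elliptic curves over $\F$, with $C=C(a,b)$, we have:
\begin{enumerate}
\item $\#C/2\equiv[b][c]$.
\item $\#D(A_1,A_2)/4\equiv([A_1]+e)([A_2]+e+\si)+e(e+\si)$, where $e=[A_1-A_2]$. For $\si=0$ this is $1$ exactly when at least two of $A_1,A_2,A_1-A_2$ are non-squares. For $\si=1$ it is $1$ exactly when $A_1A_2$, $A_1(A_1-A_2)$ and $A_2(A_2-A_1)$ are all non-squares.
\item $\#D(1,w^2)/8\equiv[w][1-w^2]+\si[1+w]$.
\item If $b=m^2$ and $\si=1$, then $\#C/4\equiv[c][2m(a+m)]$.
\item If $c=-bw^2$ with $w\neq-1$, then $\psi(C)=[w][b]+\si[1+w]$ depends only on $N$ and $\#C$. For $\si=1$ it equals $\#C/4$ modulo $2$.
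\item If moreover $\si=[b]=0$, then $\#C\equiv2N-6\pmod{16}$ if and only if $b$ is a fourth power, $[w]=0$ and $[1+w]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $4\mid\#C$ if and only if $C$ or $C(-2a,4c)$ has full $2$-torsion.

(2) The quotient is odd if and only if the descent map $(X,X+A_1)$ is injective on the $2$-torsion. The formula is the determinant of the vectors $([A_1A_2],[A_1])$ and $([-A_1],[A_1]+e)$.

(3) The point $(0,0)$ is divisible by $2$, with halves at $X=\pm w$. If $\si=[1-w^2]=0$, all the $4$-torsion is rational. Otherwise $16$ divides the order if and only if $\pm w$ and $1\pm w$ are both squares for one choice of sign.

(4) Apply (2) to the isogenous curve $D(-2a+2m,-2a-2m)$.

(5) If $b=m^2$, then $2m(a+m)(1+w)=(a+m+mw)^2$. With (4), this settles the case $\si=1$, $[b]=0$. The isogeny, which replaces $w$ by $1/w$, then settles $\si=[b]=1$. If $\si=[b]=0$, then $4\mid\#C$ and $\psi=0$. Let $\si=0$ and $[b]=1$. Translation by $(0,0)$ exchanges square and non-square abscissae. Hence $\#C=2+4n$, where $n$ counts the non-zero squares $X$ for which $X^2+2aX+b$ is a square. As $(N-1)/2$ is even, $n$ modulo $2$ is the class of the product of $X^2+2aX+b$ over all non-zero squares $X$. With $A=a+\sqrt c$, this product is the norm of $A^{(N-1)/2}-1=\sqrt b/A-1$, namely $\pm2\sqrt{-1}\,w$. Thus $\#C\equiv2+4[w]\pmod8$.

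(6) The condition says that the non-trivial twist of $C$ has order $8$ modulo $16$. Write $b=m^2$ and $c=n^2$, so that $C=D(a+n,a-n)$. By (2) and (3), the condition means that $[a+n]=1$ and $[m]=[2n]=0$. Finally $[2n]=[m]+[w]$, and the identity $2(a+m)(a+n)=(a+m+n)^2$ gives $[a+n]=[m]+[1+w]$.
\end{proof}

\section{Modularity of the Frey curves}

Suppose, for a contradiction, that there is a sequence of non-trivial primitive solutions with $p\to\infty$. We pass to subsequences freely. Thus we assume that $\gcd(u,2r)$ is constant and, by a diagonal argument, that $(u,v)$ is eventually constant modulo each prime. The reduction of a Frey curve at a prime will mean this eventual reduction. If $r=5$ we use only the curve $E$.

\begin{pp}\label{mod}
For each Frey curve $C$ there is a fixed elliptic curve $C'/K^+$ such that $C[p]\simeq C'[p]$ along a subsequence. At each prime outside $2rd$, both curves have good reduction and the same number of points. At each prime dividing $2rd$ they have the same conductor exponent, and one has potentially good reduction if and only if the other does. In that case inertia acts on both through the same finite quotient. The local assertions also hold for their twists by $-1$.
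\end{pp}

\begin{proof}
An elliptic curve over a totally real abelian field unramified at $3$ is modular if it is semistable at $3$ \cite[\S6]{Fr15}. Over a totally real Galois field, curves that are semistable outside a fixed finite set have irreducible $p$-torsion for all large $p$ \cite{FS1}. By the level lowering theorems of Fujiwara, Jarvis and Rajaei, in the form \cite[Theorem 7]{FS2}, $C[p]$ therefore comes from a Hilbert newform $f$ of parallel weight $2$, trivial character and bounded level supported on $2rd$. We may take $f$ to be constant. For a prime $\mathfrak l\nmid2rd$ of norm $N$, the eigenvalue $a_{\mathfrak l}(f)$ is congruent modulo infinitely many primes to an integer of absolute value at most $N+1$. Hence it is an integer.

If $C$ is potentially multiplicative at a prime dividing $2rd$, the formulas above show that the valuation of $j(C)$ there is congruent modulo $p$ to a non-zero integer depending only on $r$ and $d$. So inertia acts on $C[p]$ with order divisible by $p$. It follows that at every prime dividing $2rd$ the conductor of $C[p]$ is that of $C$. By Propositions \ref{cond} and \ref{two}, at a prime above $2$ either the exponent is odd, or inertia acts through $Q_8$, or it has order divisible by $p$. Hence $f$ is not a principal series there. It therefore occurs in the Jacobian of a Shimura curve and corresponds to an elliptic curve $C'$ (see \cite[\S1]{Bla}).

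By the Hasse bound, a fixed prime $\mathfrak l\nmid 2rd$ is eventually of good reduction for $C$, with the same trace as $C'$. The assertions at $2rd$ follow by comparing the actions of inertia on $C[p]$ and $C'[p]$ for large $p$.
\end{proof}

Each of the curves $E'$, $G^{\pm\prime}$, $H'$ may be replaced by an isogenous one.

\section{Eliminating newforms}

The first three subsections prove the following proposition, which implies Theorem \ref{tm2}. In the fourth we finish the proof of Theorem \ref{tm1}.

\begin{pp}\label{ident}
We have $j(E')=1728$ and $\gcd(u,2r)=1$. In particular $d=2$.
\end{pp}

\subsection{Square classes}

If $g\in\mathrm{Gal}(\bar\Q/K^+)$ fixes $\alpha\neq0$, define $[\alpha](g)\in\F_2$ by $g\sqrt\alpha=(-1)^{[\alpha](g)}\sqrt\alpha$. We regard these characters as linear forms, and put
$$\si=[-1],\qquad\st=[2],\qquad\sk=[\theta^2],\qquad\se_j=[\epsilon_j],\qquad\se=\se_1 .$$
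For a fixed curve $C'$ we write $\#C'(g)=\det(1-g\mid T_2C')$. At Frobenius elements these agree with the square classes and point counts over the residue fields of $K^+$. By a prime \emph{near} $g$ we mean a prime of $\bar\Q$, outside any given finite set of residue characteristics, whose Frobenius agrees with $g$ on all the square roots and $16$-division fields under discussion. Such primes exist by Chebotarev's theorem.

At each prime outside $2rd$ we also have the classes $\xi_j=[\phi_j]$ of the reduction of the solution. A priori these are \emph{not} values of characters.

By Lemma \ref{count}(1), the point counts of $E'$ and $G^{\pm\prime}$ are even, so these curves have a rational point of order $2$. Write $E'=C(a',b')$. The same lemma gives $[b'][c']=\xi_1\sk$ at almost all primes. Hence one of $[b'],[c']$ vanishes on the kernel of $\sk$, and after an isogeny we are in one of two cases:
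\begin{itemize}
\item[\textbf{I:}] $[c']=\sk$. We put $\beta=b'$, $B'=a'+\sqrt{c'}\in K$ and $\lambda=\bar B'/B'$.
\item[\textbf{II:}] $[c']=0$. We put $\beta=1$.
\end{itemize}
In both cases $\beta$ is totally positive and has even valuation outside $2rd$, and
\begin{equation}\label{inert}
\xi_j=[\beta_j]\quad\text{for all $j$, at every prime outside $2rd$ with }\sk=1 .
\end{equation}

Since $E$ has good reduction at $3$, we have $3\nmid u$. Hence $\phi\equiv-\theta^2$ or $\phi\equiv1-\theta^2=4/(2-\omega)$ modulo $3$. Also $\epsilon\equiv-1/(2+\omega)$. Therefore
\begin{equation}\label{three}
\xi_j=\si+\sk,\qquad\se_j=\st=\si\qquad\text{for all $j$, at every prime above }3 .
\end{equation}
At these primes $(\si,\sk)\neq(0,0)$, because the residue degree $f$ is minimal with $3^f\equiv\pm1\pmod r$.

\begin{lemma}\label{kron}
Proposition \ref{ident} holds if we are in case I and $\lambda$ is a unit.
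\end{lemma}

\begin{proof}
As $\lambda\bar\lambda=1$, Kronecker's theorem shows that $\lambda$ is a root of unity. It is a Legendre parameter of $E'=D(B',\bar B')$. If $\lambda\neq-1$, then $1-\lambda$ is prime to $2$. In that case $E'$ has potentially good reduction at $2$ with $3\nmid\ord\Delta$, so inertia has order divisible by $3$. This contradicts Proposition \ref{cond}. Hence $j(E')=1728$. So $E$ has potentially good reduction at $2$ and at $\rr$, which gives $\gcd(u,2r)=1$.
\end{proof}

The number $\lambda$ is a unit outside $2rd$, and also above the primes that do not split in $K/K^+$. If $r=5$, no prime dividing $2rd$ splits, so case I is finished. Case II is then impossible by (\ref{inert}) and (\ref{three}), because $(\si,\sk)=(0,1)$ at $3$. \emph{Until the end of the proof of Proposition \ref{ident} we assume that $r\geq7$.}

\begin{lemma}\label{match}
After isogenies, $G^{\pm\prime}=C(a^\pm,b^\pm)$ with
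$$[b^+]=[\beta_1]+\se,\qquad[c^+]=[\beta_2]+\se+\si,\qquad[b^-]=[b^+]+\sk,\qquad[c^-]=[c^+]+\sk .$$
Moreover, $\beta$ has even valuation at every prime $\neq\rr$.
\end{lemma}

\begin{proof}
Fix a sign and let $\ell_1,\ell_2$ be the asserted values of $[b^\pm],[c^\pm]$. The forms $\ell_1,\ell_2,\sk$ are independent. Indeed, a sum containing exactly one of $\ell_1,\ell_2$ has mixed signs, $\ell_1+\ell_2$ and $\sk$ are totally negative, and $\ell_3=\ell_1+\ell_2+\sk$ has odd valuation at $\rr$. By (\ref{inert}) and Lemma \ref{count}(1), the conditions $[b^\pm]=[c^\pm]=\sk=1$ and $\ell_1=\ell_2=\sk=1$ define the same set. So $[b^\pm],[c^\pm]$ are two distinct members of $\{\ell_1,\ell_2,\ell_3\}$.

Potentially good reduction gives $\ord_\rr b^\pm=\ord_\rr c^\pm$. For one of the two signs, $\ell_1$ and $\ell_2$ have even valuation at $\rr$, and then $\ell_3$ is excluded. At primes with $\sk=0$ the curves $G^+$ and $G^-$ have the same classes $[b],[c]$. So for the other sign $[b^\pm][c^\pm]=\ell_1\ell_2$ holds where $\sk=0$ as well as where $\sk=1$. This excludes $\ell_3$ again.

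At the primes dividing $d$ but not $2r$, good reduction of $G^{+\prime}$ shows that $\beta$ has even valuation. A prime above $2$ is fixed by $\zeta\mapsto\zeta^2$, so there $\ord\beta_1=\ord\beta_2$. Suppose this is odd. Then $b^+$ and $c^+$ have odd valuations, which are equal since $b^++c^+$ is a square. After an isogeny and a scaling both valuations are $1$. The curve then has type $III$ and $\ord\Delta=9$, hence exponent $8$. This contradicts Proposition \ref{two}.
\end{proof}

In particular, at every prime outside $2rd$ and for every $j$,
\begin{equation}\label{star}
(\xi_j+\se_j)(\xi_{2j}+\se_j+\si)=([\beta_j]+\se_j)([\beta_{2j}]+\se_j+\si).
\end{equation}

We can now finish case I when $u$ is odd, so that $d=2$. At a prime above $2$, two of $B',\bar B',B'-\bar B'$ have the same valuation and the third exceeds it by some $m\geq0$. Then $\ord\Delta(E')\equiv4+2m\pmod6$, and $\ord j(E')=8-2m$ if $m>0$. Inertia acts through a finite $2$-group, so $m$ is $1$ or $4$. For $m=4$, the curve $E'$ would be a quadratic twist of a curve with good reduction, and its exponent would not be $5$. Thus $m=1$. As $\beta=B'\bar B'$ has even valuation, $B'$ and $\bar B'$ have the same valuation. So $\lambda$ is a unit and Lemma \ref{kron} applies.

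It remains to reach a contradiction when $u$ is even, and when $u$ is odd and we are in case II.

\subsection{Comparing $G^+$ with $H$}

Given a prime of $\bar\Q$ above $2$, let $I$ be its inertia group. Choose $\tau_2\in I$ with $[\alpha](\tau_2)\equiv\ord\alpha$ for all algebraic $\alpha\in L^*$. Similarly, let $\tau_r$ lift a generator of tame inertia at a prime above $\rr$. Multiplication by $\tau_2$ changes $\st$ and preserves $\si,\sk,\se_j,[\beta_j]$. Multiplication by $\tau_r$ changes $\sk$ and every $\se_j$, preserves $\si$ and $\st$, and shifts all the $[\beta_j]$ by the same amount.

Suppose that $u$ is even. By Proposition \ref{cond}(3), $I$ acts on the Tate module of the twist of $H'$ by $-1$ through the trivial and cyclotomic characters. So the point count of that twist vanishes on $I$, and
\begin{equation}\label{tate}
\#H'\equiv8\,\si\st\pmod{16}\quad\text{on }I .
\end{equation}
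By Lemma \ref{count}(2) and (\ref{star}), we get $([\beta_1]+\se)([\beta_2]+\se+\si)=\se(\se+\si)$ on $I$. The forms $\se$ and $\si$ are independent on $I$ by Proposition \ref{two}. Therefore
\begin{equation}\label{onI}
[\beta_1]=[\beta_2]\in\{0,\si\}\quad\text{on }I .
\end{equation}
This also holds, trivially, in case II.

The totally real field $F=K^+(\sqrt{\beta_1\beta_2})$ is thus unramified at all finite primes. We work on $G_F=\mathrm{Gal}(\bar\Q/F)$, and put $\gamma=[\beta]+\se$. Over $F$ we have $c^+=-b^+w_G^2$ with $w_G\neq-1$. Let $\tilde H=D(\phi_1/\beta,\phi_2/\beta)$ and $\tilde H'$ be the twists of $H$ and $H'$ by $\beta$. By Lemma \ref{count}(2) and (\ref{star}), $8$ divides $\#\tilde H'$ on $G_F$. By Katz's theorem \cite{Katz}, $\tilde H'$ is isogenous over $F$ to a curve with a subgroup of rational points of order $8$. Dividing by a point of order $2$ if this subgroup is cyclic, we may take it to be $\Z/2\times\Z/4$. The curve then has the form $D(1,w_H^2)$. Define quadratic forms on $G_F$ by
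\begin{align*}
\psi_G&=[w_G]\gamma+\si[1+w_G],\\
\psi_H&=[w_H][1-w_H^2]+\si[1+w_H]\equiv\#\tilde H'/8,
\end{align*}
and put $\Theta=\psi_G+\psi_H$.

\begin{lemma}\label{theta}
Consider a prime outside $2rd$ at which $[\beta_1]=[\beta_2]$ and $\xi_1=\xi_2$. If $\xi_1=[\beta]$, then $\Theta=0$ at that prime. If $\xi_1\neq[\beta]$ and $\si=1$, then $\Theta=\st$ there. Moreover, $\Theta=\kappa\,\si(1+\sk)$ on $G_F$ for a constant $\kappa\in\F_2$.
\end{lemma}

\begin{proof}
Write $\phi_2/\phi_1=w^2$ in the residue field. By Lemma \ref{count}(5), $\psi_G=\psi(G^+)$. As $[1-w^2]=[\phi_1/\epsilon]$, this equals $\#D(1,w^2)/8$ by Lemma \ref{count}(3). If $\xi_1=[\beta]$, then $\tilde H\simeq D(1,w^2)$. Otherwise $\tilde H$ is the non-trivial twist, and for $\si=1$ the two counts add up to $2N+2\equiv8\st\pmod{16}$. This proves the first two assertions.

By (\ref{inert}), $\Theta$ vanishes where $\sk=1$. Hence $\Theta=(1+\sk)\Lambda$ with $\Lambda$ linear. Where $\si=0$ and $\gamma=1$, (\ref{star}) gives $\xi_1=\xi_2=[\beta]$, so $\Theta$ vanishes there too. The forms $\si,\sk,\gamma$ are independent on $G_F$, as their signs and valuations at $\rr$ show. So $\Lambda$ lies in the span of $\si$ and $\sk$.
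\end{proof}

\begin{lemma}
The integer $u$ is even, and $K^+(\sqrt\beta)$ is unramified at $2$.
\end{lemma}

\begin{proof}
Take $\tau\in I$ with $\si(\tau)=1$. By Proposition \ref{two} and (\ref{onI}), $w_G$ is a unit and $\ord(1+w_G)$ is odd. So $\psi_G(\tau\tau_2)\neq\psi_G(\tau)$. By Lemma \ref{theta} it follows that $\psi_H(\tau\tau_2)\neq\psi_H(\tau)$.

Let $u$ be even. If $[\beta]=\si$ on $I$, then $\#\tilde H'$ vanishes on $I$, a contradiction. By (\ref{onI}), $[\beta]=0$ on $I$.

Let $u$ be odd, so that $\beta=1$ and $H'$ is isogenous to $D(1,w_H^2)$. Inverting $w_H$ if necessary, we suppose it integral at our prime. If $\ord w_H>0$, then $1-w_H^2$ is a square in $L$ and $1+w_H$ is a unit. If $w_H\not\equiv0,1\pmod2$, then $w_H$ and $1\pm w_H$ are units. In both cases $\psi_H(\tau\tau_2)=\psi_H(\tau)$. Hence $w_H\equiv1\pmod2$. The twist of $H'$ by $-1$ is isogenous to $D(1,1-w_H^2)$, so $H'$ has exponent $4$ by Proposition \ref{cond}(1). But $H$ has exponent $3$.
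\end{proof}

By Lemma \ref{norm}, $\ord_\rr\beta$ is even and $[\beta]=0$ at some prime above $3$. Let $g_3$ denote a Frobenius element at an arbitrary prime above $3$.

\begin{lemma}\label{at3}
We have $\si(g_3)=\sk(g_3)=1$ and $\kappa=0$. Moreover, $\xi_1=\xi_2$ at primes near $g_3\tau_r$.
\end{lemma}

\begin{proof}
If $\si(g_3)=0$, then $\sk(g_3)=1$. By (\ref{inert}) and (\ref{three}), $[\beta]=1$ at all primes above $3$, which is false. So $\si(g_3)=1$.

Consider a prime with $\si=1$ at which all the $\se_j$ are equal. The left side of (\ref{star}) is $1$ for some $j=2^n$ exactly when the periodic sequence $\xi_1,\xi_2,\xi_4,\dots$ is not constant, and similarly for the right side. So this sequence is constant if and only if $[\beta_1],[\beta_2],[\beta_4],\dots$ is constant. By (\ref{three}), the latter holds at $g_3$, hence at $g_3\tau_2$, $g_3\tau_r$ and $g_3\tau_2\tau_r$. Therefore $\xi_1=\xi_2$ near these three elements. One of them has $\si=1$ and $\sk=\st=0$, so Lemma \ref{theta} gives $\kappa=0$.

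Since $\st(g_3)=1$, the same lemma now gives $[\beta]=\xi_1=1+\sk$ at all primes above $3$. Hence $\sk(g_3)=1$.
\end{proof}

Thus $3^f\equiv-1\pmod r$ with $f$ odd. So $-3$ is a square modulo $r$, and $r\equiv1\pmod3$. This ends the proof of Theorem \ref{tm2}.

\subsection{The remaining case with $d=2$ and $u$ even}

The curve $E'$ has even $\ord_\rr b'$ in case I and even $\ord_\rr c'$ in case II. So it cannot have potentially good reduction at $\rr$ with inertia of order $4$. Hence $r\mid u$. It follows that $E'$ is multiplicative at all primes dividing $2r$, and that $G^{-\prime}$ has good reduction at $\rr$.

The field $F_1=K^+(\sqrt{\beta_1},\sqrt{\beta_2})$ is totally real and unramified at all finite primes. Over $F_1$, write $b^-=\alpha^2\theta_2^2/\epsilon$ and $c^-=-b^-w^2$ with $w\neq-1$. Above $2$, the element $\phi_1$ is a square in $L$, so Proposition \ref{two} shows that $\ord\alpha$ is even, $w$ is a unit and $\ord(1+w)$ is odd. Above $\rr$, good reduction shows that $\ord\alpha$ is even and $w$ is a unit. There $\ord(1+w)$ is even, because $1-w^2=(a^-)^2/b^-$ and one of $1\pm w$ is a unit. Therefore, for any choice of $\tau_2$ and $\tau_r$,
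\begin{equation}\label{tt}
\si=[\alpha]=[b^-]=[w]=0,\qquad\sk=[1+w]=1\qquad\text{at }\tau_2\tau_r .
\end{equation}

\begin{lemma}\label{eight}
We have $8\mid\#E'(\tau_2\tau_r)$.
\end{lemma}

\begin{proof}
At a prime near $\tau_2\tau_r$, the elements $\phi_1,\phi_2$ are squares by (\ref{inert}). Twist the reductions of $G^-$ and $G^{-\prime}$ by a common element so that $b^-$ becomes a fourth power, and apply Lemma \ref{count}(6) to both. It follows that the quotient $\phi_1/\alpha^2$ of their coefficients $b$ is a fourth power. Thus $\phi_1=m^2$ with $[m]=0$. Now $E$ is isogenous to $D(-2v+2m,-2v-2m)$, whose two parameters have non-square product $4\theta^2u^2$ and square difference $4m$. Apply Lemma \ref{count}(2).
\end{proof}

Let $D(A_1,A_2)$ be a curve isogenous to $E'$ over $F_1$, and put $A_3=A_1-A_2$. At a prime of multiplicative reduction, two of the $A_i$ have the same even valuation. The third has larger valuation, larger by at least $5$ if the prime divides $2$. So Lemmas \ref{eight} and \ref{count}(2) give:
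\begin{itemize}
\item[$(*)$] If one $A_i$ has odd valuation at a prime above $\rr$, then the other two have even valuation at all primes above $2$.
\end{itemize}
By (\ref{three}) and Lemma \ref{at3}, at a prime above $3$ we have $[\phi]=0$ and $N\equiv3\pmod8$. For a curve $C(a,m^2)$ over such a residue field with $[c]=1$, put $A=a+\sqrt c$ and $\nu=m/A$. Then $\nu\bar\nu=1$ and $\bar A/A=\nu^2$. Since $\nu=(1+\nu)/(1+\bar\nu)$ and $1+\nu$ has norm $2(a+m)/m$, Lemma \ref{count}(4) gives
\begin{equation}\label{torus}
(\bar A/A)^{(N+1)/4}=(-1)^{\#C/4}.
\end{equation}
For $E$, the quotient $\bar B/B$ reduces to $-1$ or $-\zeta^{\pm1}$, and $(N+1)/4$ is an odd multiple of $r$. Hence $\#E'\equiv4\pmod8$ at all primes above $3$.

\medskip
\textbf{Case I.} Take $A_1,A_2=-2a'\pm2\sqrt\beta$. The product $A_1A_2=4c'$ has odd valuation above $\rr$. By $(*)$, $A_3=4\sqrt\beta$ has even valuation above $2$, so $4$ divides the valuations of $B'\bar B'$ there. By multiplicative reduction, the smaller of $\ord B'$ and $\ord\bar B'$ is even. Hence $4\mid\ord\lambda$ at all primes above $2$, while $\lambda$ is a unit elsewhere. Multiplicative reduction at $\rr$ gives $\lambda\equiv1\pmod{1-\zeta}$.

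Let $\lambda_0$ be the norm of $\lambda$ to $K_0$, and $h$ the odd class number of $K_0$. By Kronecker's theorem, $\lambda_0^h=\varrho\,(\nu/\bar\nu)^4$, where $\nu\in K_0$ is a unit outside $2$ and $\varrho$ is a root of unity. Reducing modulo $1-\zeta$ shows that $\varrho$ has odd order. Modulo a prime above $3$, the order of $\nu/\bar\nu$ divides $N+1\equiv4\pmod8$, so $\lambda_0$ has odd order. On the other hand, (\ref{torus}) shows that $-\lambda$ has odd order modulo every prime above $3$. As $[K:K_0]$ is odd, the same holds for $-\lambda_0$. This is a contradiction.

\medskip
\textbf{Case II.} Here $F_1=K^+$ and $\beta=1$. Put
$$D_1=-A_2A_3,\qquad D_2=A_1A_3,\qquad D_3=A_1A_2 .$$
By Lemma \ref{count}(2), all three are non-squares at every prime above $3$. They cannot all be non-squares at a prime with $\si=\st=1$, $\sk=0$ and $\xi_1=\xi_2$. Indeed, at such a prime $\Theta=0$ forces $\xi_1=0$, and then $8\mid\#E$ by Lemma \ref{count}(4).

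By Lemma \ref{at3} this remark applies near $g_3\tau_r$. So some $A_i$ has odd valuation at $\rr$, and after permuting the $2$-torsion points we may suppose it is $A_1$. By $(*)$, $D_1$ has even valuation at all primes.

If $A_1$ has odd valuation at every prime above $2$, then $D_1=A_2^2(1-A_1/A_2)$ is a local square at these primes. This contradicts Lemma \ref{norm}.

Otherwise, choose $\tau_2$ at a prime where all the $A_i$ have even valuation. Let $\iota$ be any complex conjugation and put $g=\iota\tau_2\tau_r$, so that $\si=\st=1$ and $\sk=0$ at $g$. Since $\#G^{-\prime}(\iota)=0$, (\ref{tt}) and Lemma \ref{count}(5) give $\#G^{-\prime}(g)\equiv4\pmod8$. By Lemma \ref{count}(1) and (4), this forces $[b]\neq[c]$ for $G^-$ near $g$, that is, $\xi_1=\xi_2$. So the $D_i$ are not all non-squares at $g$. Now exactly one $D_i$ is negative at $\iota$, and the classes of $D_1,D_2,D_3$ at $\tau_2\tau_r$ are $0,1,1$. So the negative one is not $D_1$. Thus $D_1$ is totally positive, which again contradicts Lemma \ref{norm}.

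This ends the proof of Proposition \ref{ident}.

\subsection{The newform with complex multiplication}

Now $r\geq5$ is arbitrary again. By Proposition \ref{ident}, $u$ and $\Phi$ are coprime with product $z^p$. So $u=U^p$ and $\Phi=Z^p$. Since $E[p]\simeq E'[p]$ and $E'$ has complex multiplication, Theorem \ref{cusp} gives
\begin{equation}\label{upper}
|U|<rp^5 .
\end{equation}
We show that $U$ must be much larger.

Let $\ell$ be a prime with $\ell\equiv3\pmod4$, $\ell\equiv2\pmod r$ and $\ell^r<p$. By the Hasse bound, the Frey curve $E$ of the solution with exponent $p$ has good reduction above $\ell$ and the same traces as $E'$. So it is supersingular there. Its Legendre parameter $(v-\theta u)/(v+\theta u)$ therefore reduces into $\F_{\ell^2}$. But $\ell\nmid u$ and $\theta\notin\F_{\ell^2}$, so $\ell\mid v$. By (\ref{Phi}), $Z^p\equiv U^{(r-1)p}$, and hence $Z\equiv U^{r-1}\pmod\ell$. Also $Z>U^{r-1}$, because $v\neq0$. So $Z$ exceeds the product of all these $\ell$, and the prime number theorem for progressions gives
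\begin{equation}\label{lower}
\log Z\gg_rp^{1/r}.
\end{equation}

Put $\mu=1-\bar B/B=2\theta u/B$. The ideal $(x+\zeta y)$ is the $p$-th power of an ideal of norm $Z$ that is prime to its conjugate. If $h$ is the class number of $K$, it follows that $(1-\mu)^{2rh}=\alpha^p$, where $\alpha\in K$ has height $O_r(\log Z)$ and is not a root of unity. Lower bounds for linear forms in logarithms \cite{BW} give $\log|\alpha^p-1|\geq-O_r(\log p\log Z)$ in every embedding. Moreover $|\alpha^p-1|\leq2rh|\mu|$. Since
$$N_{K/\Q}(\mu)=2^{r-1}(U^{r-1}/Z)^p,$$
we obtain $U^{r-1}\geq Z^{1/2}$ for large $p$. This contradicts (\ref{upper}) and (\ref{lower}), and ends the proof of Theorem \ref{tm1}.

\section{Cartan images over $\Q(\zeta_r)$}\label{cartan}

In this section we prove Theorem \ref{cusp}. Let $\cG=\mathrm{PGL}_2(\F_p)$, let $T$ be its diagonal torus, and let $\cU$ be the group of matrices $\mathbf n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Let $\Pi$ be the set of irreducible representations of $\cG$ of dimension $>1$. Their characters are real. Each has a non-zero $T$-fixed vector, unique up to scalars except for the Steinberg representation. The representation induced from a non-trivial character of $\cU$ is the sum of all $\pi\in\Pi$, each taken once.

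Let $\tilde X\to X_0(4)$ be the $\cG$-cover over $\Q$ that classifies bases of the $p$-torsion up to scalars. With $\Gamma=\Gamma_0(4)/\{\pm1\}$, its complex points are $\cG\times_\Gamma\mathfrak H^*$. Let $\Omega$ be its space of regular differentials. We write the restriction of $\eta\in\Omega$ to $\{g\}\times\mathfrak H$ as $\sum_{n\geq1}a_n(\eta,g)t^n\,dt/t$, where $t=e^{2\pi i\tau/p}$. Then
$$a_n(h^*\eta,g)=a_n(\eta,hg),\qquad a_n(\eta,g\,\mathbf n(b))=\zeta_p^{nb}a_n(\eta,g).$$
The substitution $\tau\mapsto p\tau$ identifies $\tilde X/T$ with $X_0(4p^2)$. As $X_0(4)$ has genus $0$, only members of $\Pi$ occur in $\Omega$. So $\Omega$ is the sum of Hecke eigenspaces $\Omega_f$, where $f$ runs over the newforms of weight $2$, trivial character and level dividing $4p^2$.

Each $\Omega_f$ is a multiple of a single $\pi\in\Pi$, which we call the \emph{type} of $f$. Indeed, the local component of $f$ at $p$ is not a twist of an unramified representation, since there are no newforms of level dividing $4$. Its vectors fixed by the principal congruence subgroup therefore form an irreducible principal series, Steinberg twist or cuspidal representation of $\cG$.

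\begin{pp}\label{nonvan}
Let $p$ be sufficiently large in terms of $r$. For every $\pi\in\Pi$ and every non-trivial character $\chi$ modulo $r$, there is a newform $f$ of type $\pi$ with $L(f\otimes\chi,1)\neq0$.
\end{pp}

\begin{proof}
Newforms of level $p$ have Steinberg type, and for large $p$ one of them has $L(f\otimes\chi,1)\neq0$ by Duke's theorem \cite{Duke}. So let $\pi$ be any other member of $\Pi$, acting unitarily on $V$, and let $\mathbf v$ be a $T$-fixed unit vector.

\emph{Step 1.} We claim that $\langle g\mathbf v,\mathbf v\rangle=O(p^{-1/2})$ if $g=\left(\begin{smallmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{smallmatrix}\right)$ does not normalize $T$. This inner product is the average of the character of $\pi$ over $gT$. The representation $\pi$ is attached to a non-trivial character $\nu$ of a group $S$, which is either $\F_p^*$ or the norm one group of $\F_{p^2}$. For $s\in S$ put $y_s=s+2+s^{-1}$. By the character table of $\cG$, the sum of the character over $gT$ is
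$$\pm\sum_{s\in S}\nu(s)\,\#\{a\in\F_p^*:(g_{11}a+g_{22})^2=ay_s\det g\}+O(1).$$
Put $k=g_{11}g_{22}/\det g$. If $k\in\{0,1\}$, the count is constant for $s\neq\pm1$, so the sum is $O(1)$. Otherwise the count is $1+\big(\frac{y_s(y_s-4k)}p\big)$. The function $y_s(y_s-4k)$ has simple zeros on the torus, so Weil's bound gives $O(\sqrt p)$. This proves the claim.

For $1\leq a<r$ put $\mathbf v_a=\mathbf n(a/r)\mathbf v$. The cusps $a/r$ are not $\Gamma$-equivalent to $\infty$. Hence the unordered pairs $\gamma\{a/r,\infty\}$, for $\gamma\in\Gamma$ and $1\leq a<r$, are all distinct. By the claim, any fixed finite collection of the vectors $\gamma\mathbf v_a$ is orthonormal up to $O(p^{-1/2})$, uniformly in $\pi$.

\emph{Step 2.} Let $\mathcal D$ be the group of degree zero divisors on $\mathbb P^1(\Q)$. We show that the modular symbol
$$e=\sum_a\bar\chi(a)\,\{a/r,\infty\}\otimes\mathbf v_a\ \in\ (\mathcal D\otimes V)_\Gamma$$
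is non-zero for large $p$. The group $\Gamma$ is free on $\gamma_1=\mathbf n(1)$ and $\gamma_2=\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$. The ideal quadrilateral $R$ with vertices $\infty,-\frac12,0,\frac12$ is a fundamental domain. Its translates and their edges give an exact sequence $0\to C_2\to C_1\to\mathcal D\to0$, with $C_2=\Z[\Gamma]$ and $C_1=\Z[\Gamma]^2$. Choose $P_a\in C_1$ mapping to $\{a/r,\infty\}$. If $e=0$, there is $\mathbf y\in V$ with
$$\sum_a\bar\chi(a)P_a\otimes\mathbf v_a=\partial R\otimes\mathbf y\quad\text{in }(C_1\otimes V)_\Gamma=V^2 .$$
The left side is bounded in terms of $r$. The coordinates of the right side have norms $\|\gamma_i\mathbf y-\mathbf y\|$. The space $V$ has no $\Gamma$-invariant vectors, so Selberg's theorem, in the form of property $(\tau)$ \cite[Ch.~4]{Lub}, gives $\|\mathbf y\|=O_r(1)$.

Apply the map $P\otimes\mathbf w\mapsto\sum_\gamma\langle\gamma\mathbf w,\mathbf v_1\rangle\,\gamma P$, with values in infinite chains. By Step 1, the boundary of $\sum_\gamma\langle\gamma\mathbf y,\mathbf v_1\rangle\,\gamma R$ equals $P_1+O(p^{-1/2})$ on any fixed finite set of edges. The dual graph of the tiling is a tree, so there is a bounded function $\Xi:\Gamma\to\Z$, independent of $p$, such that $\sum\Xi(\gamma)\gamma R$ has boundary $P_1$. On any fixed finite subset of $\Gamma$, the numbers $\langle\gamma\mathbf y,\mathbf v_1\rangle-\Xi(\gamma)$ are therefore constant up to $O(p^{-1/2})$.

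Since $P_1$ is not the boundary of a finite chain, $\Xi$ takes two different values infinitely often. Given $n$, fix $n$ elements of $\Gamma$ for each of these two values. For large $p$, at least $n$ of the $2n$ elements satisfy $|\langle\mathbf y,\gamma^{-1}\mathbf v_1\rangle|\geq1/3$. Near orthonormality gives $\|\mathbf y\|^2\geq n/10$. This is a contradiction if $n$ is large in terms of $r$.

\emph{Step 3.} Acting by the integer translation congruent to $-a/r$ modulo $p$, we rewrite $e$ as $\bar\chi(p)\sum_a\bar\chi(a)\{pa/r,\infty\}\otimes\mathbf v$. Up to a scalar, this is the $\pi$-component of the twisted winding element $\sum_a\bar\chi(a)\{a/r,\infty\}$ on $X_0(4p^2)$. That element is closed, because the cusps $a/r$ are all equivalent and $\chi\neq1$. So $e$ pairs non-trivially with an eigenform of type $\pi$ or with its complex conjugate. By Birch's formula, this pairing is a multiple of $L(f\otimes\chi,1)$ or of its complex conjugate.
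\end{proof}

Put $m_p=p^3(p^2-1)$. Let $\delta_{\cU}$ be the function on $\cG$ that is supported on $\cU$ and satisfies $\delta_{\cU}(\mathbf n(b))=\zeta_p^b$.

\begin{lemma}\label{diff}
For $p$ large and each $\chi\neq1$, there is a differential $\eta_\chi$ in the sum of the $\Omega_f$ with $L(f\otimes\chi,1)\neq0$ that has the following properties. All the $a_n(\eta_\chi,g)$ are algebraic and integral at odd primes, and $a_1(\eta_\chi,g)=m_p\delta_{\cU}(g)$.
\end{lemma}

\begin{proof}
For each $\pi$ take $f$ as in Proposition \ref{nonvan}, and view it as a $T$-invariant element of $\Omega_f$. Put $\eta_\pi=\frac1p\sum_b\zeta_p^{-b}\,\mathbf n(b)^*f$. The expansion of $\eta_\pi$ at $\mathrm{diag}(a,1)$ is $\sum_{n\equiv a\,(p)}a_n(f)t^n$, which is integral. Since $\cG=T\Gamma$, the other expansions are those of these modular forms at other cusps. They are integral outside $2p$ by the $q$-expansion principle. For a form of weight $k$ whose level is exactly divisible by $p$, the $p$-adic valuations of the expansions at two cusps differ by at most $k(1+\frac1{p-1})$ \cite[VII.3]{DR}. So all expansions of $p^3\eta_\pi$ are integral at odd primes.

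The function $a_1(\eta_\pi,\cdot)$ lies in the $\pi$-component of the representation induced from $\cU$. It transforms by the same character of $\cU$ on both sides and takes the value $1$ at the identity. By multiplicity one it is proportional to the $\pi$-component of $\delta_{\cU}$, whose value at the identity is $p\dim\pi/\#\cG=\dim\pi/(p^2-1)$. So we may take $\eta_\chi=p^3\sum_\pi(\dim\pi)\,\eta_\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
Let $\cN\subset\cG$ be the image of the Cartan normalizer. Its order is prime to $p$, and $X=\tilde X/\cN$ is geometrically connected. Let $J$ be the Jacobian of $X$. Under $X_0(4)\simeq X(2)$, the Legendre parameter becomes a coordinate on $X_0(4)$ with expansion in $16q(1+q\Z[[q]])$, and corresponding elliptic curves are $2$-isogenous up to twist. Over $K$, the curve $E$ is a twist of the Legendre curve with parameter $\mu=2\theta u/B$. So there is a point $P\in X(K)$ above $\mu$.

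Let $\ell$ be a prime dividing $U$, and put $m=\ord_\ell U$. Embed $\bar\Q$ in $\bar\Q_\ell$, with $\ord\ell=1$. For each $\sigma\in\mathrm{Gal}(K/\Q)$ we have $\ord\mu^\sigma=pm$. By Tate uniformization, $P^\sigma$ is the image of a point in the cuspidal disc of $\tilde X$ labelled by some $g_\sigma\in\cG$. The parameter $t_\sigma$ of this point has valuation $m$, and $16t_\sigma^p/\mu^\sigma$ reduces to $1$.

For $\chi\neq1$, the differential $\eta=\sum_{h\in\cN}(g_1^{-1}h)^*\eta_\chi$ descends to $X$. Its coefficients are $\ell$-integral, and $a_1(\eta,g)=m_p\varphi(g)$, where
$$\varphi(g)=\sum_{h\in\cN}\delta_{\cU}(g_1^{-1}hg).$$
The function $\varphi$ does not depend on $\chi$. Since $p\nmid\#\cN$, its values are $0$ or $p$-th roots of unity, and $\varphi(g_1)=1$.

Let $\log_\eta:J(\bar\Q_\ell)\to\bar\Q_\ell$ be the abelian logarithm attached to $\eta$. Differences of cusps are torsion by the Manin--Drinfeld theorem, so we may evaluate $\log_\eta$ at points of $X$, with any cusp as base point. On a disc it is computed by termwise integration, whatever the reduction of $X$ (see \cite[\S3]{KRZ}). Since $\ell$ is odd, $\ord(t_\sigma^n/n)\geq2m$ for $n\geq2$. Hence
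$$\log_\eta(P^\sigma)\equiv m_p\varphi(g_\sigma)t_\sigma\pmod{\ell^{2m}}.$$
By Kato's theorem \cite[Theorem 14.2, Corollary 14.3]{Kato}, if $L(f\otimes\chi,1)\neq0$, then the $(f,\chi)$- and $(f,\bar\chi)$-eigenspaces of $J(K)\otimes\bar\Q$ vanish. The logarithm attached to a differential in $\Omega_f$ factors through the $f$-eigenspace. Therefore $\sum_\sigma\bar\chi(\sigma)\log_\eta(P^\sigma)=0$, and so
$$m_p\sum_\sigma\bar\chi(\sigma)\varphi(g_\sigma)t_\sigma\equiv0\pmod{\ell^{2m}}\qquad\text{for every }\chi\neq1 .$$
Fourier inversion on $\mathrm{Gal}(K/\Q)$ gives, for every $\sigma$,
$$(r-1)\,m_p\,\big(t_1-\varphi(g_\sigma)t_\sigma\big)\equiv0\pmod{\ell^{2m}}.$$
Take $\sigma:\zeta\mapsto\zeta^2$. The $p$-th power of $\varphi(g_\sigma)t_\sigma/t_1$ is either $0$ or has the same reduction as $\theta_2/\theta_1=\omega/(\omega+2)$. In neither case does it reduce to $1$. So $t_1-\varphi(g_\sigma)t_\sigma$ has valuation exactly $m$, and $\ell^m$ divides $(r-1)m_p$.
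\end{proof}

\end{document}
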